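\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\nil}{nil}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{ithm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}

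\begin{document}
\title[Nilpotence of Hecke operators]{The order of nilpotence modulo $p$
of Hecke operators on reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Hecke operators on the mod~$p$ cohomology of level
$\Gamma_0(p^n)$ of a reductive group split at~$p$ have order of nilpotence
$O(p^{n(1-1/h)})$, where $h$ is the Coxeter number, and we prove a similar
bound in terms of the weight. When $p\equiv1$ mod~$h$ the exponent is
attained for every irreducible root system, and at every non-Eisenstein
ideal of Iwahori level of a definite unitary group.
\end{abstract}
\maketitle

\section{Introduction}
Nicolas and Serre~\cite{NS} found that on mod~$2$ modular forms of level
one and weight~$k$, the order of nilpotence of the Hecke operators grows
only like $\sqrt k$. The motivation for estimates of this kind is explained
by Medvedovsky in~\cite{Med}, where bounds $O(k^\alpha)$ with $\alpha<1$
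are proved for other primes in situations of genus zero. Here we ask what
becomes of the square root for a general reductive group.

Let $p$ be a prime, let $L$ be a number field, and write $F=L\otimes\Qp$
and $\cO_F=\cO_L\otimes\Zp$. Let $G$ be a connected reductive group
over~$L$, not a torus, which is split at the places above~$p$. Thus $G_F$
comes from a split group $\cG$ over~$\Z$, in which we choose a Borel
subgroup $B=TU$. The Coxeter number~$h$ is one more than the largest height
of a root. Set $K=\cG(\cO_F)$, and let $K(n)$ and $K_0(n)$ consist of the
elements which modulo~$p^n$ are trivial, respectively lie in~$B$. We fix a
neat tame level~$K^p$, and write $X_J$ for the locally symmetric space of
level~$K^pJ$. The symbol $H^i$ may be read throughout either as singular
cohomology or as cohomology with compact support.

Let $E/\Qp$ be a sufficiently large finite extension, with integers~$\cO$,
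uniformiser~$\varpi$ and residue field~$\F$. Let $\T$ be the $\cO$-algebra
of spherical Hecke operators at a non-empty set of places away from~$p$
where $K^p$ is hyperspecial, and let $\m$ be a maximal ideal of~$\T$ with
residue field~$\F$. For a finite $\T$-module~$Y$, the order of nilpotence
$\nil Y$ is the least $N\geq0$ with $\m^NY_\m=0$. We let $q$ be the least
degree in which $H^q(X_{K(1)},\F)_\m\neq0$.

A dominant weight $\lambda=(\lambda_\tau)_{\tau:L\to E}$ defines a
character $\lambda:B(F)\to E^\times$. The algebraic functions
$f:G(F)\to E$ with $f(gb)=\lambda(b)f(g)$ form an irreducible
representation~$V_\lambda$, and those with $f(K)\subseteq\cO$ form a
$K$-stable lattice~$M_\lambda$. Put $\Mbar_\lambda=M_\lambda/\varpi$ and
$|\lambda|=\max_\alpha\sum_\tau\langle\lambda_\tau,\alpha^\vee\rangle$,
where $\alpha$ runs over the roots. Corollaries~\ref{cor:upper}
and~\ref{cor:lower} below together give the following theorem.

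\begin{ithm}
There is a constant $C$ such that for all $i$, all $n\geq1$ and all
dominant~$\lambda$,
\[\nil H^i(X_{K_0(n)},\F)\leq Cp^{n(1-1/h)},\qquad
\nil H^q(X_K,\Mbar_\lambda)\leq C(1+|\lambda|)^{1-1/h}.\]
Suppose in addition that $p\equiv1\pmod h$, and that one of the following
holds.
\begin{enumerate}
\item[(E)] $L=\Q$, $G=\cG$ is semisimple with irreducible root system,
$K^p\subseteq\cG(\widehat{\Z}^p)$, cohomology has compact support, and $\m$
is the kernel of the degree map $\T\to\F$.
\item[(U)] $G$ is a definite unitary group as in~\S\ref{sec:coh}, $L$ has a
place~$\p$ with $L_\p=\Qp$, and $\m$ is any non-Eisenstein ideal with
$H^0(X_{K_0(1)},\F)_\m\neq0$.
\end{enumerate}
Fix a strictly dominant weight $\mu$ which is trivial modulo~$\varpi$ on
$T(\cO_F)$. Then there is $c>0$ such that for all large $n$ and~$k$,
\[\nil H^q(X_{K_0(n)},\F)\geq cp^{n(1-1/h)},\qquad
\nil H^q(X_K,\Mbar_{k\mu})\geq ck^{1-1/h}.\]
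\end{ithm}

The exponent is thus $1/2$ for $\SL_2$, but $2/3$ for $\SL_3$, $3/4$ for
$\Sp_4$ and $29/30$ for~$E_8$. In case~(E) the degree $q$ is the rank
of~$G$. In case~(U) we have $q=0$, and $H^0(X_K,\Mbar_\lambda)$ is the
reduction of a lattice in the classical forms of weight~$\lambda$ and level
prime to~$p$. The lower bound then also applies to the reduction
modulo~$\varpi$ of the Hecke algebra of these forms, so the square root law
fails for unitary groups in three or more variables.

The choice of lattice matters. For the reduction of an algebraic
representation defined over~$\cO$, on which $K(1)$ acts trivially, the
order of nilpotence is bounded (Lemma~\ref{lem:linear}). Since we use
singular cohomology and not $q$-expansions, our theorem is an analogue of
that of~\cite{NS} and does not contain it. We do not prove the bound in
terms of the weight in degrees above~$q$, nor the lower bounds outside the
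cases listed.

We have not seen an exponent proved or predicted in print for groups of
higher rank. The upper bound rests on two devices which Marshall~\cite{Mar}
used for $\SL_2$, in order to bound dimensions of spaces of automorphic
forms: one exchanges the weight for a level $\Gamma_0(p^n)$, and one
conjugates this level by an element of the torus. For the lower bound we
use Kostant's cyclic elements~\cite{Kos} to find principal series which
have $K_0(n)$-fixed vectors and are induced from characters of order about
$p^{n(1-1/h)}$. We then detect these characters with Hecke operators away
from~$p$. In case~(E) this is done with modular symbols, as in~\cite{AR},
and in case~(U) with Bellovin's $(\varphi,\Gamma)$-modules~\cite{Bel}.

\subsection{Notation}
The valuation $v$ on $\Qpbar$ has $v(p)=1$. The letter $C$ denotes a
positive constant, independent of $n$, $k$ and~$\lambda$, which may change
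from line to line. We write $x_\alpha$ for the root subgroups of~$\cG$,
$U^-$ for the group opposite to~$U$, and $W$ for the Weyl group. Set
$t=\prod_{\alpha>0}\alpha^\vee(p)$, so that $\alpha(t)=p^{2\hgt(\alpha)}$
for every root~$\alpha$. Given $n\geq1$ we always put
\[a=\lfloor n/2h\rfloor,\qquad s=n-2a,\]
so that $s\geq1$ and $n(1-1/h)\leq s\leq n(1-1/h)+2$.

\section{Group-theoretic lemmas}
The lemmas of this section are local at~$p$, and Hecke operators play no
part in them.

\begin{lemma}\label{lem:conj}
We have $K(s)\subseteq t^aK_0(n)t^{-a}\subseteq K$.
\end{lemma}
\begin{proof}
By the Iwahori decomposition, the middle group is generated by $T(\cO_F)$
and the groups $x_\alpha(p^{2a\hgt(\alpha)}\cO_F)$ and
$x_{-\alpha}(p^{n-2a\hgt(\alpha)}\cO_F)$ for $\alpha>0$. Since
$1\leq\hgt(\alpha)\leq h-1$ and $2ah\leq n$, all of these exponents lie
between $0$ and~$s$. This suffices, because $K(s)$ is generated by a
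subgroup of $T(\cO_F)$ and the groups $x_{\pm\alpha}(p^s\cO_F)$.
\end{proof}

\begin{lemma}\label{lem:loewy}
For $m\geq1$, every $\F[K/K(m)]$-module has a filtration of length at most
$Cp^m$ with semisimple graded pieces, where $C$ is independent of~$m$.
\end{lemma}
\begin{proof}
We may assume $m\geq2$. The group $K(2)$ is uniform; let $g_1,\dots,g_d$ be
a minimal set of topological generators. The graded ring of $\F[[K(2)]]$
for its augmentation ideal is a commutative polynomial ring in the classes
of the $g_i-1$, by \cite[Theorem~7.24]{DDMS}. Now
$(g_i-1)^{p^m}=g_i^{p^m}-1$ vanishes in $\F[K(2)/K(m)]$, so the
augmentation ideal~$I$ of this ring satisfies $I^{dp^m}=0$. The graded
pieces of the $I$-adic filtration of a module are representations of the
fixed finite group $K/K(2)$, and so have bounded Loewy length.
\end{proof}

\begin{lemma}\label{lem:lattice}
Let $n\geq1$.
\begin{enumerate}
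\item If $p^n>|\lambda|$, then $\Mbar_\lambda$ embeds in
$\Ind_{K_0(n)}^K\theta$ for a smooth character
$\theta:K_0(n)\to\F^\times$.
\item If $\mu$ is as in the theorem, there is a constant $C$ such that
$\Ind_{K_0(n)}^K\F$ embeds in $\Mbar_{k\mu}$ whenever $k\geq Cp^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
By its definition, $\Mbar_\lambda$ is a space of $\F$-valued functions
on~$K$, with $K$ acting by left translation.

(1) Take $f\in M_\lambda$, $g\in K$, $u\in\cO_F$ and $\alpha>0$. For right
translation $f$ is a highest weight vector of weight~$\lambda$, so
$z\mapsto f(gx_{-\alpha}(uz))$ is a polynomial of degree at most
$|\lambda|$. It maps $\Zp$ to~$\cO$, and is therefore an $\cO$-linear
combination of the $\binom zj$ with $j<p^n$. Its values at $0$ and $p^n$
are then congruent modulo~$p$. So the reduction of~$f$ is right invariant
under $U^-(F)\cap K(n)$, and transforms under $K_0(n)$ by the character
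$K_0(n)\to T(\cO_F/p)\to\F^\times$ obtained from~$\lambda$.

(2) It is enough to find $f\in M_{k\mu}$ which reduces to the
characteristic function of $K_0(n)$. Let $\sigma\in M_\mu$ be the highest
weight matrix coefficient, given on the big cell by $\sigma(u^-b)=\mu(b)$.
As $\mu$ is strictly dominant, $\sigma$ vanishes exactly off the big cell,
both in characteristic zero and modulo~$\varpi$. Writing
$\Omega=U^-(\cO_F)B(\cO_F)$, we see that $\sigma$ reduces to the
characteristic function of~$\Omega$.

The root subgroups and a $\Zp$-basis of $\cO_F$ give coordinates
$z_1,\dots,z_d$ identifying $U^-(\cO_F)$ with $\Zp^d$, and
$U^-(F)\cap K(n)$ with $p^n\Zp^d$. Regard them as right $B$-invariant
functions on the big cell. For some fixed~$e$, each $\sigma^ez_i$ is
regular on the whole group and lies in~$M_{e\mu}$. Put
\[P=\prod_{i=1}^d\binom{z_i-1}{p^n-1},\qquad f=\sigma^kP.\]
The polynomial $P$ has degree $D=d(p^n-1)$, and $p^DP$ has coefficients
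in~$\Zp$. If $(k-eD)v(\varpi)>D$, it follows that $f\in V_{k\mu}$ and that
$f$ maps $K\setminus\Omega$ into $\varpi\cO$. On~$\Omega$ the function $f$
is integral and congruent to~$P$. By Lucas' theorem, $P$ is $1$ modulo~$p$
if every $z_i$ is divisible by~$p^n$, and is $0$ modulo~$p$ otherwise.
\end{proof}

In the next lemma, $I_n\subseteq\cG(\Zp)$ is the preimage of $B(\Z/p^n)$.

\begin{lemma}\label{lem:kostant}
Assume that the root system of $\cG$ is irreducible and that
$p\equiv1\pmod h$. There is a continuous homomorphism
$\beta:T(\Zp)\to\Zp$, independent of~$n$, with the following properties.
\begin{enumerate}
\item The conjugates of $\beta$ under $W$ are distinct, and
$\beta\circ\alpha^\vee\neq0$ for every root~$\alpha$. If $\cG=\GL_h$, the
components $\beta_1,\dots,\beta_h:\Zp^\times\to\Zp$ are distinct and
non-zero.
\item Suppose that $\zeta^{p^s}=1$, and that
$\chi:T(\Qp)\to\Qpbar^\times$ is a character which equals $\zeta^\beta$ on
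$T(\Zp)$. Then there is a non-zero function $\phi_p$ on $\cG(\Qp)/I_n$ with
$\phi_p(bg)=\chi(b)\phi_p(g)$ for all $b\in B(\Qp)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\mathfrak g\supset\mathfrak b\supset\mathfrak t$ for the Lie
algebras of $\cG\supset B\supset T$, write $e_\alpha$ for the root vectors,
and let $\kappa$ be the Killing form. Let $\alpha_1,\dots,\alpha_r$ be the
simple roots and $\tilde\alpha$ the highest root. For $y\neq0$ the cyclic
element
\[Z_y=e_{\alpha_1}+\dots+e_{\alpha_r}+ye_{-\tilde\alpha}\]
is regular semisimple \cite[\S6]{Kos}. We also recall from~\cite{Kos} that
the invariant polynomials on $[\mathfrak g,\mathfrak g]$ have homogeneous
generators $f_1,\dots,f_r$, which we take to be rational, with
$\deg f_r=h$ and $\deg f_i<h$ for $i<r$, and that every primitive $h$th
root of unity is an eigenvalue of a Coxeter element on~$\mathfrak t$.

Choose such a root of unity $\omega\in\Qp$ and an eigenvector
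$\xi\in\mathfrak t(\Qp)$ for it; then $\xi$ lies in
$[\mathfrak g,\mathfrak g]$. Over $\Qpbar$ the torus conjugates $Z_y$ to
$zZ_{yz^{-h}}$ for any $z\neq0$. Hence $f_r(Z_y)=yf_r(Z_1)$, and each of
$\xi$ and $Z_y$ is conjugate to its multiple by~$\omega$. So
$f_1,\dots,f_{r-1}$ vanish on both. Neither element is nilpotent, so $f_r$
vanishes on neither, and we can choose $y\in\Qp^\times$ with
$f_r(Z_y)=f_r(\xi)$. The semisimple elements $\xi$ and $Z=Z_y$ are now
conjugate over~$\Qpbar$. In particular $\xi$ is regular, with
centraliser~$T$, and by Hilbert~90 we have $\xi=\Ad(g_0)Z$ for some
$g_0\in\cG(\Qp)$.

Set $\beta(u)=p^m\kappa(\xi,\log u)$, for a large integer~$m$ to be fixed
in a moment. Part~(1) holds because $\xi$ is regular and, in the case of
$\GL_h$, has as its entries a non-zero constant times the $h$th roots of
unity.

Let $e$ be the order of $\cG(\Z/p^2)$. If $j\in I_n$, then $j^e$ is trivial
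modulo~$p^2$, and is congruent modulo~$p^n$ to an element of $B(\Zp)$ which
is also trivial modulo~$p^2$. The logarithm preserves such congruences, so
$e\log j\in\mathfrak b(\Zp)+p^n\mathfrak g(\Zp)$. The linear form
$\kappa(Z,\cdot)$ involves only the coefficients of the $e_{-\alpha_i}$ and
of~$e_{\tilde\alpha}$. In $\Ad(t^a)(e\log j)$ these are divisible by $p^s$
and by $p^{2a(h-1)}$ respectively, and $2a(h-1)\geq s-2h$. We can therefore
fix~$m$, independently of~$n$, so that $\beta$ takes values in~$\Zp$ and
\[p^m\kappa(Z,\Ad(t^a)\log j)\in p^s\Zp\qquad\text{for all }j\in I_n.\]

Put $g_1=g_0t^a$, and suppose that $b=g_1jg_1^{-1}$ lies in $B(\Qp)$, with
$j\in I_n$. Then $b$ lies in a compact subgroup, so its image $u$ in
$T(\Qp)$ lies in $T(\Zp)$, and
\[\beta(u)=p^m\kappa(\xi,\log b)=p^m\kappa(Z,\Ad(t^a)\log j)\in p^s\Zp.\]
Thus $\chi$ is trivial on $B(\Qp)\cap g_1I_ng_1^{-1}$. We may therefore
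define $\phi_p(bg_1j)=\chi(b)$ on $B(\Qp)g_1I_n$, and extend by zero.
\end{proof}

\begin{lemma}\label{lem:roots}
Let $b_1,\dots,b_m\in\Zp$ be distinct, and let $c_1,\dots,c_m\in\Zp$ be not
all divisible by~$p$. If $s$ is large and $\zeta$ has order~$p^s$, then
$v(\sum_ic_i\zeta^{b_i})\leq Cp^{-s}$.
\end{lemma}
\begin{proof}
Choose $j$ so that the $b_i$ are distinct modulo~$p^j$. The series
$\sum_ic_i(1+Y)^{b_i}$ is non-zero in
$\F_p[Y]/(Y^{p^j})=\F_p[\Z/p^j]$, so it has a first unit coefficient, in
degree~$d$ say. For large~$s$, its value at $\zeta-1$ has valuation
$dv(\zeta-1)\leq2dp^{-s}$.
\end{proof}

\section{Cohomology and Galois representations: definitions and
lemmas}\label{sec:coh}
Let $X_\infty$ be the symmetric space of $G(L\otimes\mathbb R)$, taken
modulo the $\Q$-split part of the centre, so that
$X_J=G(L)\backslash(X_\infty\times G(\A_{L,f})/K^pJ)$ for $J$ compact open
in~$G(F)$. A finite smooth $\F[J]$-module $V$ gives a local system
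on~$X_J$. The action of~$\T$ on $H^i(X_J,V)$ is compatible with long exact
sequences and with Shapiro's lemma. Since $\T$ involves no place above~$p$,
it is also compatible with the isomorphisms $X_J\cong X_{gJg^{-1}}$ given
by translation by $g\in G(F)$.

\begin{lemma}\label{lem:linear}
If $V$ is a finite $\F[K/K(m)]$-module, then $\nil H^i(X_K,V)\leq Cp^m$,
with $C$ independent of $i$, $m$ and~$V$.
\end{lemma}
\begin{proof}
The group $K$ has only finitely many smooth irreducible representations
over~$\F$, so $\nil H^i(X_K,V)$ is bounded for semisimple~$V$. It is
subadditive in short exact sequences, and Lemma~\ref{lem:loewy} finishes
the proof.
\end{proof}

We say that an $\cO$-algebra map $\psi:\T\to\Zpbar$ \emph{lifts}~$\m$ if
$v(\psi(x))>0$ for all $x\in\m$.

\begin{lemma}\label{lem:bottom}
Let $J\subseteq K$ be an open subgroup.
\begin{enumerate}
\item We have $H^i(X_J,V)_\m=0$ for all $i<q$ and all~$V$. In particular
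the functor $H^q(X_J,\cdot)_\m$ is left exact.
\item If $\psi$ lifts $\m$ and occurs in $H^q(X_J,\Qpbar)$, then
$\nil H^q(X_J,\F)\geq v(\varpi)/v(\psi(x))$ for all $x\in\m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Shapiro's lemma and d\'evissage we may assume that $J=K$ and that
$K(1)$ acts trivially on~$V$. Now use the Hochschild--Serre spectral
sequence for $X_{K(1)}\to X_K$.

(2) By~(1), the $\cO$-module $Y=H^q(X_J,\cO)_\m$ is free, and $Y/\varpi$
embeds in $H^q(X_J,\F)_\m$. If $\m^N$ kills the latter then
$x^NY\subseteq\varpi Y$. Since $\psi(x)$ is an eigenvalue of $x$ on~$Y$, we
get $Nv(\psi(x))\geq v(\varpi)$.
\end{proof}

We now say what is needed about the two cases of the theorem. In case~(E),
let $r$ be the rank of~$G$, and let $\St\subseteq\Z[G(\Q)/B(\Q)]$ be the
Steinberg module, that is, the reduced homology of the Tits building in
degree $r-1$. It contains the class $\sum_{w\in W}\sgn(w)wB(\Q)$ of the
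standard apartment. By~\cite{BS}, the bordification of $X_\infty$ is
contractible, and its boundary has the homotopy type of the building, which
has no other reduced homology. Consequently $H^i_c(X_J,\cdot)=0$ for $i<r$,
and there is a $\T$-equivariant isomorphism
\begin{equation}\label{eq:symbols}
H^r_c(X_J,\Qpbar)\cong\operatorname{Hom}_{G(\Q)}
\bigl(\St,\operatorname{Maps}(G(\A_f)/K^pJ,\Qpbar)\bigr).
\end{equation}

In case~(U) we use the setting of \cite[\S2]{Ger}. So $L$ is totally real,
$L'/L$ is a CM extension unramified at all finite places and split
above~$p$, and $G$ is a unitary group in $h$ variables for $L'/L$, compact
at infinity and quasi-split at all finite places. The level $K^p$ is
hyperspecial at the inert places, $\T$ is formed using almost all split
places, and $\cG=\GL_h$. To an automorphic representation~$\pi$ of tame
level~$K^p$ with eigenvalues~$\psi$ is attached an $h$-dimensional
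$p$-adic representation $\rho_\psi$ of the absolute Galois group of~$L'$.
Its traces lie in $\psi(\T)$, by the Chebotarev density theorem. If $\psi$
lifts~$\m$, the semisimplified reduction $\rhobar$ depends only on~$\m$,
and $\m$ is called non-Eisenstein if $\rhobar$ is absolutely irreducible.
In that case $\rho_\psi$ is de Rham at the place of $L'$ used to identify
$G(L_\p)$ with $\GL_h(\Qp)$. Up to semisimplification and an unramified
twist, its Weil--Deligne representation there corresponds to $\pi_\p$ under
the local Langlands correspondence~\cite{BLGGT}.

The following lemma lets us see the ramification of $\pi_\p$ in the ring
$\psi(\T)$. We identify the cyclotomic Galois group $\Gamma$
with~$\Zp^\times$.

\begin{lemma}\label{lem:trianguline}
Assume $p>2$. Let $R$ be a complete noetherian local $\cO$-algebra with
residue field~$\F$, and let $\rho:\Gal(\Qpbar/\Qp)\to\GL_h(R)$ be
continuous. There is an element $\gamma\neq1$ of $1+p\Zp$ with the
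following property. If $\eta:R\to\Zpbar$ is a local homomorphism, and the
$(\varphi,\Gamma)$-module of $\eta\circ\rho$ over the Robba ring has a
submodule of rank one with parameter $\delta:\Qp^\times\to\Qpbar^\times$,
then $v(\eta(x))\leq v(\delta(\gamma)-1)$ for some $x\in\m_R$.
\end{lemma}
\begin{proof}
Choose a finite set of generators of~$\m_R$ containing~$\varpi$. For each
generator~$x$, let $A_0$ be the $x$-adic completion of $R[\m_R/x]$, and put
$A=A_0[1/x]$, a pseudoaffinoid algebra. Every~$\eta$ extends to one of
these finitely many algebras, namely to one for which $v(\eta(x))$ is
least. It therefore suffices to fix~$x$, and to prove the inequality for
all $\eta:A\to\Qpbar$ and all $\gamma$ close enough to~$1$.

We use the main theorem of~\cite{Bel}, which for $x=\varpi$ goes back
to~\cite{BC}. For some large~$N$, it attaches to~$\rho$ a vector bundle~$D$
on the relative annulus $|x|^{1/N}\leq|Y|<1$ over~$A$. This bundle has a
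continuous semilinear action of~$\Gamma$, where
$\gamma(Y)=(1+Y)^\gamma-1$, and a compatible isomorphism
$\varphi^*D\cong D$ over the annulus $|x|^{1/pN}\leq|Y|<1$. Its
fibre~$D_\eta$ gives, on extending scalars to the Robba ring, the usual
$(\varphi,\Gamma)$-module of $\eta\circ\rho$.

The circle $|Y|^N=|x|$ has the ring of definition
$S=A_0[[Y]]\langle x/Y^N,Y^N/x\rangle$. For $\gamma$ close to~$1$ we have
$\gamma(Y)/Y\in1+xS$, so $\gamma$ acts trivially on~$S/x$. Let $D_0$ be the
$S$-span of a finite set of generators of~$D$ over this circle. By
continuity, $\gamma-1$ sends each generator into $xD_0$ if $\gamma$ is
close to~$1$, and then $(\gamma-1)D_0\subseteq xD_0$. So on the sections
of~$D_\eta$ over the circle, with the norm defined by the image of~$D_0$,
the operator $\gamma-1$ has norm at most~$|\eta(x)|$.

By hypothesis $D_\eta$ has a non-zero section~$z$ near $|Y|=1$ with
$\varphi(z)=\delta(p)z$ and $\gamma(z)=\delta(\gamma)z$. Apply the usual
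left inverse of~$\varphi$ to the first equation. This shows that if $z$
converges for $0<v(Y)\leq\epsilon$, and $p\epsilon\leq v(\eta(x))/N$, then
it converges for $0<v(Y)\leq p\epsilon$. Hence $z$ extends to the whole
annulus. Its restriction to the circle is a non-zero eigenvector
of~$\gamma$, and so $|\delta(\gamma)-1|\leq|\eta(x)|$.
\end{proof}

\section{Computations with Hecke eigenvalues}
The upper bounds now follow quickly.

\begin{cor}\label{cor:upper}
For all $i$, all $n\geq1$ and all dominant $\lambda$ we have
$\nil H^i(X_{K_0(n)},\F)\leq Cp^{n(1-1/h)}$ and
$\nil H^q(X_K,\Mbar_\lambda)\leq C(1+|\lambda|)^{1-1/h}$.
\end{cor}
\begin{proof}
Let $\theta:K_0(n)\to\F^\times$ be a smooth character, put
$J=t^aK_0(n)t^{-a}$, and let $\theta'$ be the conjugate character of~$J$.
Lemma~\ref{lem:conj} gives $J\subseteq K$, so there are isomorphisms of
$\T$-modules
\[H^i(X_{K_0(n)},\theta)\cong H^i(X_J,\theta')\cong
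H^i(X_K,\Ind_J^K\theta').\]
It also gives $K(s)\subseteq J$. Since $K(s)$ is pro-$p$ and normal in~$K$,
it acts trivially on $\Ind_J^K\theta'$. By Lemma~\ref{lem:linear},
\[\nil H^i(X_{K_0(n)},\theta)\leq Cp^s\leq Cp^{n(1-1/h)}.\]
Taking $\theta=1$ proves the first bound. For the second, let $n\geq1$ be
least with $p^n>|\lambda|$, so that $p^n\leq p(1+|\lambda|)$. By
Lemmas~\ref{lem:lattice}(1) and~\ref{lem:bottom}(1),
$H^q(X_K,\Mbar_\lambda)_\m$ embeds in some $H^q(X_{K_0(n)},\theta)_\m$.
\end{proof}

For the rest of the paper we assume that $p\equiv1\pmod h$. We take $\beta$
as in Lemma~\ref{lem:kostant}, and let $\zeta$ be a root of unity of
order~$p^s$. We also take $n$ so large that the $W$-conjugates of the
character $\zeta^\beta$ are distinct.

\begin{lemma}\label{lem:E}
In case \textup{(E)} we have $q=r$. For large $n$ there is a $\psi$
lifting~$\m$ which occurs in $H^q(X_{K_0(n)},\Qpbar)$, and an $x\in\m$ with
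$v(\psi(x))\leq Cp^{-s}$.
\end{lemma}
\begin{proof}
We have $T(\A_f)=T(\Q)T(\widehat\Z)$, and $\beta$ kills the finite group
$T(\Z)$. So $\zeta^\beta$ extends uniquely to a character~$\chi$ of
$T(\Q)\backslash T(\A_f)$ unramified outside~$p$, and $\chi$ has $p$-power
order. Let $\phi_p$ be given by Lemma~\ref{lem:kostant}(2). For
$\ell\neq p$ define $\phi_\ell(bj)=\chi_\ell(b)$, where $b\in B(\Q_\ell)$
and $j\in\cG(\Z_\ell)$. The product $\phi$ of these functions is a function
on $B(\Q)\backslash G(\A_f)/K^pK_0(n)$. Sending $gB(\Q)$ to
$\phi(g^{-1}\,\cdot\,)$ and restricting to~$\St$, we obtain
from~\eqref{eq:symbols} a class in $H^r_c(X_{K_0(n)},\Qpbar)$.

We claim that this class is non-zero. Choose $g_1\in G(\Qp)$ with
$\phi_p(g_1)\neq0$, and represent $W$ in~$\cG(\Z)$. For $u\in T(\Zp)$, the
image of the standard apartment takes at $ug_1$ the value
\[\sum_{w\in W}\sgn(w)\chi_p(w^{-1}uw)\phi(w^{-1}g_1).\]
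This is a linear combination of distinct characters of~$u$, and the
coefficient for $w=1$ is non-zero. The claim follows.

The class is an eigenvector for~$\T$, with eigenvalues $\psi$ say. An
operator at~$\ell$ whose cosets are the $b_i\cG(\Z_\ell)$, with
$b_i\in B(\Q_\ell)$, acts by $\sum_i\chi_\ell(b_i)$. This is congruent to
its degree, so $\psi$ lifts~$\m$. Lemma~\ref{lem:bottom}(1) now gives
$q\leq r$, and hence $q=r$.

Fix a prime $\ell$ used in~$\T$ and a non-zero dominant
cocharacter~$\nu_0$. Let $T_\ell$ be the double coset of $\nu_0(\ell)$, and
put $x=T_\ell-\deg T_\ell$. For a cocharacter~$\nu$, let $c_\nu$ be the
number of cosets of~$T_\ell$ which meet $U(\Q_\ell)\nu(\ell)$, and set
$b(\nu)=-\beta(\nu(\ell))$. Then
\[\psi(x)=\sum_\nu c_\nu\zeta^{b(\nu)}-\deg T_\ell,\]
and neither $c_\nu$ nor $b(\nu)$ depends on~$n$. By the triangularity and
$W$-invariance of the Satake transform, $c_\nu$ vanishes outside the convex
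hull of $W\nu_0$, and is a power of~$\ell$ for $\nu\in W\nu_0$.

Since $\ell$ has infinite order in $\Zp^\times$,
Lemma~\ref{lem:kostant}(1) shows that $b(\alpha^\vee)\neq0$ for every
root~$\alpha$. Choose a $\Q$-linear map $\Qp\to\Q$ which kills none of
these numbers. Its composite with~$b$ is a linear form vanishing on no
coroot. This form has a positive maximum on the convex hull of $W\nu_0$,
attained at a single point $\nu_1\in W\nu_0$. So the exponent $b(\nu_1)$ is
non-zero and occurs only once in our formula for $\psi(x)$, with
coefficient prime to~$p$. We conclude by Lemma~\ref{lem:roots}.
\end{proof}

\begin{lemma}\label{lem:U}
In case \textup{(U)}, for large $n$ there is a $\psi$ lifting~$\m$ which
occurs in $H^0(X_{K_0(n)},\Qpbar)$, and an $x\in\m$ with
$v(\psi(x))\leq Cp^{-s}$.
\end{lemma}
\begin{proof}
By \cite[Theorem~7.7]{Roc}, the character $\zeta^\beta$ extends to a
character~$\tilde\chi$, with the same values, of an open subgroup $J_\p$ of
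the Iwahori subgroup of $\GL_h(\Qp)$, and $(J_\p,\tilde\chi)$ is a type.
That is, an irreducible smooth representation contains~$\tilde\chi$ exactly
when it is a subquotient of a principal series induced from an extension of
$\zeta^\beta$ to $T(\Qp)$.

Let $J\subseteq K_0(1)$ be obtained by replacing the factor at~$\p$
with~$J_\p$. Consider the $\cO[\zeta]$-valued functions on
$G(L)\backslash G(\A_{L,f})/K^p$ which transform under~$J$
by~$\tilde\chi$. As the level is neat and $\tilde\chi$ has $p$-power order,
the reduction of this module is $H^0(X_J,\F)$, up to an extension of
scalars. This contains $H^0(X_{K_0(1)},\F)$, so the module has non-zero
localisation at~$\m$. We obtain an automorphic representation~$\pi$,
trivial at infinity, whose eigenvalues $\psi$ lift~$\m$, and which has a
non-zero $K^p$-fixed vector on which $J$ acts by~$\tilde\chi$.

The characters $\zeta^{\beta_i}$ are distinct, so the principal series in
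question are irreducible, and $\pi_\p$ is one of them. By
Lemma~\ref{lem:kostant}(2), $\pi_\p$ has a non-zero $I_n$-fixed vector.
Hence $\psi$ occurs in $H^0(X_{K_0(n)},\Qpbar)$.

Since $\rhobar$ is absolutely irreducible, $\rho_\psi$ can be realised as a
lift of $\rhobar$ over the local ring $\psi(\T)$, by~\cite{Car}. Let $R$ be
the universal lifting ring of the restriction of $\rhobar$ to
$\Gal(\Qpbar/\Qp)$ at our chosen place. It does not depend on~$n$, and we
have a local homomorphism $\eta:R\to\psi(\T)$. By local-global
compatibility, $\eta$ corresponds to a representation which becomes
crystalline over an abelian extension of~$\Qp$, with inertial type given by
the~$\zeta^{\beta_i}$. By the dictionary of~\cite{Ber}, a line in its
Dieudonn\'e module which is stable under Frobenius and the Galois group
gives a $(\varphi,\Gamma)$-submodule of rank one. The parameter of this
submodule satisfies
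\[\delta(u)=u^m\zeta^{\pm\beta_i(u)}\qquad(u\in\Zp^\times)\]
for some $i$ and some integer~$m$, the sign depending on normalisations.

Let $\gamma$ be given by Lemma~\ref{lem:trianguline}. Then
$\gamma^m\equiv1\pmod p$, and $\beta_i(\gamma)$ is one of $h$ fixed
non-zero elements of~$\Zp$. So $v(\delta(\gamma)-1)\leq Cp^{-s}$ for
large~$n$. That lemma now provides an element of the maximal ideal
$\psi(\m)$ of $\psi(\T)$ with valuation at most $Cp^{-s}$.
\end{proof}

\begin{cor}\label{cor:lower}
In cases \textup{(E)} and \textup{(U)} there is $c>0$ such that
$\nil H^q(X_{K_0(n)},\F)\geq cp^{n(1-1/h)}$ and
$\nil H^q(X_K,\Mbar_{k\mu})\geq ck^{1-1/h}$ for all large $n$ and~$k$.
\end{cor}
\begin{proof}
Since $s\geq n(1-1/h)$, the first bound follows from
Lemma~\ref{lem:bottom}(2) together with Lemma~\ref{lem:E} or~\ref{lem:U}.
For the second, take $C$ as in Lemma~\ref{lem:lattice}(2), and let $n$ be
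greatest with $Cp^n\leq k$. By that lemma and Lemma~\ref{lem:bottom}(1),
$H^q(X_{K_0(n)},\F)_\m$ embeds in $H^q(X_K,\Mbar_{k\mu})_\m$. As
$p^n>k/Cp$, the second bound follows from the first.
\end{proof}

\end{document}
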